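\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\dif}{\,\mathrm{d}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}

\title[Nonuniqueness of small entropy solutions in 1D]{Nonuniqueness of small entropy solutions for 1D hyperbolic systems of conservation laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the entropy inequality does not imply uniqueness for strictly hyperbolic systems of conservation laws in one space dimension. The entropy is uniformly convex, all the fields are genuinely nonlinear, and the datum is arbitrarily small in $C^\gamma$, for any prescribed $\gamma<1$. The examples are $4\times4$ deformations of the equations of a planar elastic string. Uniqueness fails for the string as well, among $C^\gamma$ solutions that conserve the energy. The proof adapts Vishik's instability method, in the form given by Castro, Faraco, Mengual and Solera, and uses no external force.
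\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the Cauchy problem for a system of conservation laws
\begin{equation}\label{eq:CL}
\partial_tU+\partial_xF(U)=0,\qquad U|_{t=0}=U^\circ,
\end{equation}
on $[0,1]\times\R$, endowed with a uniformly convex entropy $\eta$ with flux $Q$. An \emph{entropy solution} is a bounded distributional solution $U\in C([0,1];L^1_{\rm loc})$ such that
\begin{equation}\label{eq:entropy}
\partial_t\eta(U)+\partial_xQ(U)\leq0.
\end{equation}
Suppose that the system is strictly hyperbolic and that each field is genuinely nonlinear or linearly degenerate. Then entropy solutions of small total variation are unique. It is a long-standing problem whether this remains true for solutions that are only small in $L^\infty$, or continuous (see the survey \cite{Bressan24}). Our purpose is to give a negative answer.

Fix $\nu>1$. For $U=(u,v)\in\R^2\times\R^2$ close to the rest state $U_*=((\nu,0),(0,0))$, set
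$$
\sigma=u-\frac{u}{|u|}-(\nu-1,0),\qquad \eta=\frac12|v|^2+\frac12(|u|-1)^2.
$$
Given $\mu\in\R$, we study the system
\begin{equation}\label{eq:system}
\begin{aligned}
\partial_tu_1-\partial_xv_1+\mu\,\partial_x(\sigma_1^2+v_1^2)&=0,
&\qquad \partial_tu_2-\partial_xv_2&=0,\\
\partial_tv_1-\partial_x\sigma_1+\mu\,\partial_x(2\sigma_1v_1)&=0,
&\partial_tv_2-\partial_x\sigma_2+\mu\,\partial_x(v_2^2)&=0.
\end{aligned}
\end{equation}
For $\mu=0$ these are the equations of a taut planar string $r(t,x)$ obeying Hooke's law, with $u=\partial_xr$ and $v=\partial_tr$, and $\eta$ is its energy density (see \cite{KK80}).

\begin{thm}\label{thm:main}
Let $\nu>1$ and $0<\gamma<1$. There are a ball $\mathcal B$ centered at $U_*$ and $\mu_0>0$ such that the following holds for every $|\mu|\leq\mu_0$.
\begin{enumerate}[(i)]
\item On $\mathcal B$, the system \eqref{eq:system} is strictly hyperbolic and $\eta$ is a uniformly convex entropy. The four fields are genuinely nonlinear if $\mu\neq0$, and linearly degenerate if $\mu=0$.
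\item For every $\varepsilon>0$ there is a datum with
$$
U^\circ-U_*\in C_c^\gamma(\R)\cap C^\infty(\R\setminus\{0\}),\qquad \|U^\circ-U_*\|_{C^\gamma}\leq\varepsilon,
$$
that admits uncountably many entropy solutions with $\|U-U_*\|_{L^\infty}\leq\varepsilon$.
\item If $\mu=0$, these solutions belong to $C^\gamma([0,1]\times\R)$ and satisfy \eqref{eq:entropy} with equality.
\end{enumerate}
\end{thm}

The system is fixed before $\varepsilon$. The range of $\gamma$ is optimal: small Lipschitz data produce Lipschitz solutions on $[0,1]$, and these are unique among entropy solutions \cite{Dafermos79,DiPerna79}.

Our solutions satisfy \eqref{eq:entropy} for every smooth convex entropy of the system. For $\mu\neq0$ their only discontinuities are those of entropy solutions to two Burgers equations. For $\mu=0$ they have none, so no admissibility condition on shocks can restore uniqueness. In that case the string is initially straight and moves along its own axis. In one solution it stays straight, and in the others it starts to vibrate transversally.

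The proof follows the plan by which Castro, Faraco, Mengual and Solera \cite{CFMS} obtained Vishik's theorem \cite{Vishik} for the forced 2D Euler equation. They (1) find an instability for a piecewise constant profile, where it reduces to a $2\times2$ matrix, and then regularize the profile; (2) pass to self-similar variables, where the linearization is a transport operator plus a compact one; and (3) let a nonlinear perturbation grow out of $t=0$.

Two further ingredients are needed here. First, the force is replaced by fast longitudinal waves. They are stored in the datum, cross the region occupied by the slow transversal perturbation, and then leave it. Any shocks they form appear only afterwards. Second, exact self-similarity is incompatible with H\"older continuity of these waves, so we make only their \emph{envelopes} self-similar. Steps (1) and (2) are carried out for the envelope equations, and Step (3) returns to \eqref{eq:system} by compensated compactness and an invariant cone.

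The argument needs two fast and two slow families. It does not decide the problem for $2\times2$ or $3\times3$ systems, in particular for gas dynamics.

\subsection{Brief background}

For scalar laws, bounded entropy solutions are unique by Kruzhkov's theorem \cite{Kruzhkov}. For systems with data of small total variation, existence is due to Glimm \cite{Glimm}, and stability to Bressan, Liu and Yang \cite{BLY} and Bianchini and Bressan \cite{BB05}. The auxiliary regularity assumptions of the earlier uniqueness theorems in this class were removed by Chen, Krupa and Vasseur \cite{CKV} for $2\times2$ systems, and by Bressan and Guerra \cite{BG24} and Bressan and De Lellis \cite{BDL} in general. Glimm and Lax \cite{GL} solved genuinely nonlinear $2\times2$ systems for data small in $L^\infty$. Uniqueness for some of these data with infinite variation was proved by Bressan, Marconi and Vaidya \cite{BMV}.

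Uniqueness is known to fail in the presence of strong shocks \cite{Smith,Sever}, when genuine nonlinearity degenerates and nonclassical shocks appear \cite{LeFloch}, and in several space dimensions \cite{DLS,CDK}. Three results are closer to ours. Bressan and Shen \cite{BS98} observed that the $L^\infty$ theory can break down for triangular $3\times3$ systems. Using convex integration in one dimension, Chen, Vasseur and Yu \cite{CVY} obtained nonunique continuous weak solutions, and Krupa \cite{Krupa} obtained nonunique bounded ones compatible with Liu's shock condition. To our knowledge, none of these three constructions provides \eqref{eq:entropy} for a uniformly convex entropy.

The instability we use is the parametric resonance of Melde's experiment, explained by Rayleigh \cite{Rayleigh}. Envelope equations for resonant waves go back to Majda and Rosales \cite{MR84}, and their rigorous theory to Joly, M\'etivier and Rauch \cite{JMR93}. The latter authors also showed that resonance can amplify the variation of small solutions by arbitrarily large factors \cite{JMR94}. For linear wave equations with H\"older coefficients, nonuniqueness through a cascade from infinite frequency was discovered by Colombini, Jannelli and Spagnolo \cite{CJS}. Letting some unknowns of a nonlinear system carry the coefficients of a linear counterexample is an idea of M\'etivier \cite{Metivier}. In \eqref{eq:system} these coefficients cannot be prescribed freely, and the perturbation acts back on them.

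The link between self-similar instability and nonuniqueness is due to Jia and \v{S}ver\'ak \cite{JS15}; see also the book \cite{ABC}. Unforced nonuniqueness for the 2D Euler equation has recently been obtained by Coiculescu \cite{Coiculescu}, Choi \cite{Choi}, and Hou, Qin, Song and Zhang \cite{HQSZ}. As in \cite{Choi,HQSZ,HQSZ2}, our solutions are limits of finite cascades. As in \cite{HQSZ2}, the seed of each cascade is selected by shooting.

\subsection{Organization of the paper}
Section \ref{sec:sketch} states the results of the three steps and deduces Theorem \ref{thm:main} from them. The piecewise constant profile is treated in Section \ref{sec:pc} and smoothed in Section \ref{sec:reg}. Sections \ref{sec:ss} and \ref{sec:nl} contain the self-similar and the nonlinear instability. Part (i) of Theorem \ref{thm:main} is checked in Appendix \ref{sec:app}.

\section{Sketch of the proof}\label{sec:sketch}

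Let $c=\sqrt{1-1/\nu}$ be the speed of transversal waves at rest. We fix
\begin{equation}\label{eq:parameters}
c<a<b<1,\qquad \Lambda=\frac{1+c}{1-c},\qquad 1<R<\Lambda^{1-\gamma}.
\end{equation}
From now on we write $U=(z_-,w_-,w_+,z_+)$ in the affine coordinates
$$
z_\pm=u_1-\nu\mp v_1,\qquad w_\pm=\frac12\Big(u_2\mp\frac{v_2}{c}\Big),
$$
so that $U_*=0$ and $u_2=w_++w_-$. With $f_\pm(z)=\pm z+\mu z^2$ and $d=1-u_1/|u|=O(u_2^2)$, the system becomes
\begin{align}
\partial_tz_\pm+\partial_xf_\pm(z_\pm+d)&=0,\label{eq:z}\\
\partial_tw_\pm\pm c\,\partial_xw_\pm&=\mp\frac1{2c}\,\partial_x\Big(\Big(\frac1\nu-\frac1{|u|}\Big)u_2-\mu v_2^2\Big).\label{eq:w}
\end{align}
Where $w=(w_-,w_+)$ vanishes, it reduces to the independent scalar laws
\begin{equation}\label{eq:scalar}
\partial_tz_\pm+\partial_xf_\pm(z_\pm)=0.
\end{equation}
The first solution will have $w=0$. For the others, $w$ will be supported in $|x|\leq at$.

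\subsection*{Step 1.~Parametric instability}
For $j\in\Z$ and a large parameter $N$, let
$$
s_j=(-1)^j,\qquad \theta_j=\theta_j^N=N\Lambda^j(x-s_jct).
$$
These are phases of transversal waves with alternating directions. Since $c(\Lambda+1)=\Lambda-1$, the difference of two consecutive ones is the phase of a longitudinal wave:
\begin{equation}\label{eq:resonance}
\theta_j-\theta_{j-1}=N\Lambda^{j-1}(\Lambda-1)(x-s_jt).
\end{equation}
A \emph{profile} is a bounded measurable function $g\geq0$ with compact support in $(0,\infty)$. It determines the \emph{pumps}
\begin{equation}\label{eq:pump}
Z_j=Z_j^N=-\frac{8c\nu^2s_j}{N\Lambda^j}\,g_j\sin(\theta_j-\theta_{j-1}),
\qquad g_j(t,x)=R^jg\big(R^j(t-s_jx)\big).
\end{equation}
Suppose that $z_++z_-=\sum_jZ_j$, and let $\alpha_j$ be the coefficient of $e^{i\theta_j}$ in $w_{s_j}$. Formally, the leading terms of \eqref{eq:w} give the \emph{envelope system}
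\begin{equation}\label{eq:envelope}
(\partial_t+s_jc\,\partial_x)\alpha_j=g_j\alpha_{j-1}+\Lambda^{-1}g_{j+1}\alpha_{j+1},\qquad j\in\Z.
\end{equation}
This reduction is justified in Lemma \ref{lemma:step}.

The construction has a discrete scaling law. If $N'=N(R/\Lambda)^2$, then
\begin{equation}\label{eq:scaling}
R^2g_{j-2}(R^2t,R^2x)=g_j(t,x),\qquad
(\theta^N_{j-2},Z^N_{j-2})(R^2t,R^2x)=(\theta_j^{N'},Z_j^{N'})(t,x).
\end{equation}
Let $\cH=\ell^2(\Z;L^2((-b,b);\C))$. Given $\alpha\in\cH$, extended by zero, we solve \eqref{eq:envelope} with datum $\alpha$ at $t=1$ and define
$$
(\cT_g\alpha)_j(x)=\alpha_{j-2}(R^2,R^2x).
$$
By \eqref{eq:scaling}, the iterates are $(\cT_g^n\alpha)_j(x)=\alpha_{j-2n}(R^{2n},R^{2n}x)$. We fix a \emph{seed} $\alpha^*\in\cH$ with
$$
0\leq\alpha_0^*\in C_c^\infty(-a,a),\qquad \int\alpha_0^*\dif x=2,\qquad \alpha_j^*=0\quad\text{for }j\neq0.
$$

\begin{thm}\label{thm:linear}
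For every $\Gamma>2$ there is a smooth profile $g$ such that $\|\cT_g^n\alpha^*\|\geq\Gamma^n$ for all $n\geq0$.
\end{thm}

The proof has two parts.

\subsection*{Step 1.1.~Piecewise constant unstable profile}
If $g$ is constant on a long enough interval, each pump is for some time constant on the whole support of the solution. The growth of the masses $\int\alpha_j\dif x$ is then bounded below by means of a $2\times2$ matrix.

\subsection*{Step 1.2.~Regularization}
The signs in \eqref{eq:pump} make all the coefficients in \eqref{eq:envelope} nonnegative. Smoothing $g$ from above can therefore only increase the growth.

\subsection*{Step 2.~Self-similar instability}
The operator $\cT=\cT_g$ is a compact perturbation of the free transport operator $\cT_0$, which is a contraction. Hence the growth comes from finitely many eigenvalues.

\begin{thm}\label{thm:ss}
Let $\Gamma$ and $g$ be as in Theorem \ref{thm:linear}. There are numbers $\Gamma/2<\rho<\rho_+<\Gamma$ and $C\geq1$, and a bounded finite-rank projection $\Pi$ commuting with $\cT$, such that $\Pi\alpha^*\neq0$ and
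\begin{equation}\label{eq:dichotomy}
\|\cT^n(1-\Pi)\alpha\|\leq C\rho^n\|\alpha\|,\qquad
\|\Pi\alpha\|\leq C\rho_+^{-n}\|\cT^n\Pi\alpha\|,
\end{equation}
for all $\alpha\in\cH$ and $n\geq0$.
\end{thm}

We now fix $g$ by taking $\Gamma=4C_0$, where $C_0\geq\Lambda^4$ is the constant in \eqref{eq:C0}. That constant depends only on $a,b,\Lambda$. All other constants may depend on $g$ and on \eqref{eq:parameters}, but not on $N$ or $\mu$.

\subsection*{Step 3.~Nonlinear instability}
Choose $j_0$ such that
\begin{equation}\label{eq:j0}
g_j(0,x)=0\qquad\text{whenever }|j|>j_0\text{ and }\tfrac{1-b}{2}\leq|x|\leq2R^2.
\end{equation}
The datum $U^\circ$ is
\begin{equation}\label{eq:datum}
w^\circ=0,\qquad z^\circ_\pm(x)=\sum_{j\geq-j_0,\ s_j=\pm1}Z_j^N(0,x).
\end{equation}
It has compact support, and the sum is locally finite away from $x=0$. For $N\geq1$ and $j\geq-j_0$ we have $|Z_j|\leq CN^{-1}(R/\Lambda)^j$ and $|\partial_xZ_j|\leq CR^j$. By interpolation and \eqref{eq:parameters},
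\begin{equation}\label{eq:holder}
\|U^\circ\|_{C^\gamma}\leq CN^{\gamma-1}\sum_{j\geq-j_0}(R\Lambda^{\gamma-1})^j\leq CN^{\gamma-1}.
\end{equation}
Let $\bar U=(\bar z_-,0,0,\bar z_+)$, where $\bar z_\pm$ are the entropy solutions of \eqref{eq:scalar} with data $z_\pm^\circ$. We perturb $\bar U$ in the wedge
$$
\cW=\{0<t\leq1,\ |x|\leq bt\}
$$
by functions $\phi=(\zeta_-,w_-,w_+,\zeta_+)$ that contain no incoming waves, in the sense that
\begin{equation}\label{eq:support}
w=0\ \text{ for }|x|\geq at,\qquad \zeta_+=0\ \text{ for }x\leq-at,\qquad \zeta_-=0\ \text{ for }x\geq at.
\end{equation}

\begin{thm}\label{thm:nl}
There is $C\geq1$ such that the following holds for $N\geq C$ and $|\mu|\leq1/C$. The function $\bar U$ is locally Lipschitz in $\cW$, with $|\nabla_{t,x}\bar U|\leq C/t$. For every $0<\delta\leq1/(CN^2)$ there is a Lipschitz function $\phi^\delta$ on $\cW$ satisfying \eqref{eq:support} and
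\begin{equation}\label{eq:phibound}
|\phi^\delta|+t|\nabla_{t,x}\phi^\delta|\leq CN^2\delta\,t^2,
\end{equation}
such that $\bar U+\phi^\delta$ solves \eqref{eq:z}--\eqref{eq:w} in $\cW$. The transversal components $w^\delta(1,\cdot)$ are nonzero and pairwise different.
\end{thm}

\subsection*{Proof of Theorem \ref{thm:main}}
Part (i) is proved in Appendix \ref{sec:app}. For (ii) and (iii) we must extend $\bar U+\phi^\delta$ outside the wedge.

We use the following form of Kruzhkov's theorem \cite{Kruzhkov}. For a bounded datum and a bounded compactly supported source $S(t,x)$, the equation $\partial_tz+\partial_xf_\pm(z)=S$ has a unique entropy solution $z\in C([0,1];L^1_{\rm loc})$, and $\|z\|_{L^\infty}\leq\|z(0)\|_{L^\infty}+\|S\|_{L^\infty}$. (Bounded sources are reached from smooth ones by the $L^1$ contraction.) Moreover, two entropy solutions with the same source and with $|2\mu z|\leq\frac{1-b}2$ in the cone
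\begin{equation}\label{eq:cone}
\big\{(\tau,y)\,:\,0\leq\tau\leq t,\ |y-x\pm(t-\tau)|\leq\tfrac{1-b}{2}(t-\tau)\big\}
\end{equation}
coincide there if they coincide on its base.

We may assume that $\varepsilon\leq\frac{1-b}4$ and that the states of size at most $\varepsilon$ lie in $\mathcal B$. Take $N$ large, and then any $\delta$ with $N^2\delta$ small. Let $(z_-,w,z_+)=\bar U+\phi^\delta$ in $\cW$, and set
$$
S_\pm=\partial_x\big(f_\pm(z_\pm)-f_\pm(z_\pm+d)\big).
$$
Both $w$ and $S_\pm$ vanish for $|x|>at$, and we extend them by zero. Theorem \ref{thm:nl} gives $|S_\pm|\leq CN^2\delta$. Let $\tilde z_\pm$ be the entropy solution of
$$
\partial_t\tilde z_\pm+\partial_xf_\pm(\tilde z_\pm)=S_\pm,\qquad \tilde z_\pm(0)=z_\pm^\circ,
$$
and define $U^\delta=(\tilde z_-,w,\tilde z_+)$. By \eqref{eq:holder} and \eqref{eq:phibound}, our choices make $\|U^\circ\|_{C^\gamma}$ and $\|U^\delta\|_{L^\infty}$ smaller than $\varepsilon$. Also, $U^\delta\in C([0,1];L^1_{\rm loc})$ and $U^\delta(0)=U^\circ$.

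We claim that $\tilde z_\pm=z_\pm$ in $\cW$. By \eqref{eq:support} we can extend $z_+$ to $\{x<bt\}$ by setting $z_+=\bar z_+$ on $\{x<-at\}$. The extension is an entropy solution with source $S_+$ in this last set, and also in the interior of $\cW$, where it is locally Lipschitz. Its initial value on $x<0$ is $z_+^\circ$. Every cone \eqref{eq:cone} with the upper sign and vertex in $\{x<bt\}$ is contained in $\{x<bt\}$. Hence $\tilde z_+=z_+$ there. The argument for $z_-$ is symmetric.

It follows that $U^\delta$ is a locally Lipschitz solution of the system in $\{|x|<bt\}$, where it therefore conserves every entropy. In $\{|x|>at\}$ we have $w=0$, and $\tilde z_\pm$ are entropy solutions of \eqref{eq:scalar}. The restriction to $\{w=0\}$ of any smooth convex entropy $\tilde\eta$ is an entropy of \eqref{eq:scalar}, so $(f_+'-f_-')\partial_{z_+}\partial_{z_-}\tilde\eta=0$. It is thus a convex function of $z_+$ plus a convex function of $z_-$, and its entropy inequality follows from the scalar ones. The two open sets cover $\{t>0\}$, so $U^\delta$ is an entropy solution. Different values of $\delta$ give different solutions, which proves (ii).

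Finally, let $\mu=0$. The difference $\tilde z_+-\bar z_+$ vanishes for $x\leq-at$ and for $x\geq t$. For $at\leq x\leq t$ it equals $\zeta_+(\tau,a\tau)$, with $\tau=\frac{t-x}{1-a}$. It is therefore Lipschitz on $[0,1]\times\R$, and so is $\tilde z_--\bar z_-$. Since $\bar z_\pm=z_\pm^\circ(x\mp t)$, we get $U^\delta\in C^\gamma$. The equations \eqref{eq:scalar} are now linear, so \eqref{eq:entropy} is an equality in $\{|x|>at\}$ too. \qed

\section{Piecewise constant unstable profile}\label{sec:pc}

We first record how \eqref{eq:envelope} is solved. For any profile $g$ and any $T>1$, only finitely many $g_j$ are nonzero on $\{1\leq t\leq T,\ |x|\leq bt\}$. For data in $\cH$, the Duhamel series therefore converges in $C([1,T];\ell^2(L^2))$ to the unique solution supported in this set. In particular, $\cT_g$ is bounded. If the datum is nonnegative, then so is every term of the series.

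For $G>0$ we take
\begin{equation}\label{eq:ansatz}
\bar g=G\,1_{[1-b,\,(1+b)R]}.
\end{equation}

\begin{prop}\label{prop:pc}
For every $n\geq0$,
$$
\int(\cT_{\bar g}^n\alpha^*)_0\dif x\geq2\Big(\frac{q}{R}\Big)^{2n},
\qquad\text{where}\qquad
q=\frac1{\sqrt\Lambda}\sinh\Big(\frac{G(R-1)}{\sqrt\Lambda}\Big).
$$
\end{prop}

\begin{proof}
Let $\alpha\geq0$ be the solution with datum $\alpha^*$, and let $M_j(t)=\int\alpha_j(t,x)\dif x$. Fix $j\leq0$. If $R^{-j}\leq t\leq R^{1-j}$ and $|x|\leq bt$, then $R^j(t-s_jx)\in[1-b,(1+b)R]$, and thus $\bar g_j=GR^j$. We integrate the equations for $\alpha_j$ and $\alpha_{j-1}$ in $x$ and discard the nonnegative contributions of the other pumps. On this time interval we obtain, componentwise,
$$
\frac{\mathrm d}{\mathrm dt}\begin{bmatrix}M_j\\M_{j-1}\end{bmatrix}
\geq GR^jB\begin{bmatrix}M_j\\M_{j-1}\end{bmatrix},
\qquad B=\begin{bmatrix}0&1\\ \Lambda^{-1}&0\end{bmatrix}.
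$$
Since $B^2=\Lambda^{-1}I$, we have
$$
e^{\tau B}=\cosh(\tau/\sqrt\Lambda)\,I+\sqrt\Lambda\sinh(\tau/\sqrt\Lambda)\,B,
$$
and this matrix has nonnegative entries for $\tau\geq0$. Taking $\tau=G(R-1)$ gives
$$
M_{j-1}(R^{1-j})\geq qM_j(R^{-j}).
$$
By induction, $M_{-2n}(R^{2n})\geq2q^{2n}$. The integral in the statement equals $R^{-2n}M_{-2n}(R^{2n})$.
\end{proof}

\section{Regularization}\label{sec:reg}

The pumps associated with \eqref{eq:ansatz} are discontinuous, whereas the nonlinear argument requires a smooth background in the wedge. In \cite{CFMS} the corresponding difficulty is resolved by a fixed point argument. Here a comparison principle suffices.

\begin{lemma}\label{lemma:comparison}
If $g\geq\bar g$ is a profile and $0\leq\alpha\in\cH$, then $\cT_g^n\alpha\geq\cT_{\bar g}^n\alpha$ componentwise for all $n\geq0$.
\end{lemma}

\begin{proof}
Each term of the Duhamel series is an iterated integral of a product of translates of the $g_j$ and of one component of $\alpha$, with a positive coefficient. It is therefore nondecreasing in $g$.
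\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
Choose $G$ such that $(q/R)^2\geq\Gamma$, and any $g\in C_c^\infty(0,\infty)$ with $g\geq\bar g$. The Cauchy--Schwarz inequality, Lemma \ref{lemma:comparison} and Proposition \ref{prop:pc} give $\sqrt{2b}\,\|\cT_g^n\alpha^*\|\geq2\Gamma^n$.
\end{proof}

\section{Self-similar instability}\label{sec:ss}

\subsection{Preliminaries}
We need two classical results. The first follows from the analytic Fredholm theorem (see \cite{Kato}).

\begin{prop}\label{prop:fredholm}
Let $\cT_0$ and $\mathcal K$ be operators on a complex Hilbert space, with $\|\cT_0\|\leq1$ and $\mathcal K$ compact. For every $r>1$, the spectrum of $\cT_0+\mathcal K$ in $\{|\lambda|\geq r\}$ consists of finitely many eigenvalues of finite algebraic multiplicity.
\end{prop}

The second is a special case of the div--curl lemma of Murat and Tartar \cite{Murat,Tartar}. Let $\Omega=(1,R^2)\times\R$ and $D_\pm=\partial_t\pm c\,\partial_x$.

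\begin{prop}\label{prop:divcurl}
Let $y_n^\pm$ be bounded in $L_t^\infty L_x^2(\Omega)$, supported in a fixed bounded set, and weakly convergent in $L^2(\Omega)$ to $y^\pm$. If $D_\pm y_n^\pm$ is precompact in $H^{-1}_{\rm loc}(\Omega)$, then
$$
\iint_\Omega\chi\,y_n^+\overline{y_n^-}\longrightarrow\iint_\Omega\chi\,y^+\overline{y^-}
\qquad\text{for every }\chi\in C^\infty(\overline\Omega).
$$
\end{prop}

The usual statement has $\chi\in C_c^\infty(\Omega)$. The bound in $L^\infty_tL^2_x$ allows us to remove the cutoff near $t=1$ and $t=R^2$.

\subsection{The transport part and the compact part}
For $g=0$ the components are just translated, so $\|\cT_0\|=R^{-1}\leq1$.

\begin{lemma}\label{lemma:compact}
If $g$ is a smooth profile, then $\cT_g-\cT_0$ is compact.
\end{lemma}

\begin{proof}
Take data converging weakly to $0$ in $\cH$. Let $\alpha^n$ be the corresponding solutions of \eqref{eq:envelope}, and let $\beta^n$ be their differences with the free solutions. Then $\beta^n(1)=0$, and
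$$
\sum_j\|\beta_j^n(R^2)\|_{L^2}^2
=2\operatorname{Re}\sum_j\iint_\Omega\overline{\beta_j^n}\,\big(g_j\alpha^n_{j-1}+\Lambda^{-1}g_{j+1}\alpha^n_{j+1}\big).
$$
Only a fixed finite set of indices contributes. The functions $\alpha_j^n$ and $\beta_j^n$ converge weakly to $0$, and their derivatives along $D_{s_j}$ are bounded in $L^2(\Omega)$. Since $s_{j\pm1}=-s_j$, each integral tends to $0$ by Proposition \ref{prop:divcurl}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ss}}
By Proposition \ref{prop:fredholm} and Lemma \ref{lemma:compact}, we can choose $\Gamma/2<\rho<\rho_+<\Gamma$ such that $\cT$ has no spectrum in $\rho\leq|\lambda|\leq\rho_+$. The Riesz projection $\Pi$ associated with the spectrum in $|\lambda|>\rho_+$ has finite rank. The spectral radius formula, applied to $\cT$ on $\ker\Pi$ and to $\cT^{-1}$ on the range of $\Pi$, gives \eqref{eq:dichotomy}. If $\Pi\alpha^*$ were zero, we would have $\Gamma^n\leq\|\cT^n\alpha^*\|\leq C\rho^n\|\alpha^*\|$ for all $n$, which is impossible. \qed

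\section{Nonlinear instability}\label{sec:nl}

To prove Theorem \ref{thm:nl} we divide $\cW$ into the slabs $R^{-2n}\leq t\leq R^{2-2n}$, $n\geq1$, and rescale each of them to
$$
\Sigma=\{1\leq t\leq R^2,\ |x|\leq bt\}.
$$
The system is invariant under this dilation.

\subsection{The background}
Let $\mathcal Z=(\mathcal Z_-,0,0,\mathcal Z_+)$, where $\mathcal Z_\pm$ is the sum of the $Z_j^N$ with $|j|\leq j_0$ and $s_j=\pm1$. Let $\bar U_N$ be the solution with $w=0$ obtained by solving \eqref{eq:scalar} with datum $\mathcal Z(0,\cdot)$.

\begin{lemma}\label{lemma:background}
If $N$ is large and $|\mu|$ is small, then $\bar U_N$ is smooth on $[0,R^2]\times\R$, and
\begin{equation}\label{eq:background}
|\partial_x^k\bar U_N|\leq CN^{k-1},\qquad |\partial_x^k(\bar U_N-\mathcal Z)|\leq C|\mu|N^{k-1},\qquad 0\leq k\leq3.
\end{equation}
Moreover, for every $n\geq1$,
\begin{equation}\label{eq:rescaled}
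\bar U(R^{-2n}t,R^{-2n}x)=\bar U_{N(\Lambda/R)^{2n}}(t,x)\qquad\text{on }\Sigma.
\end{equation}
In particular, $|\nabla_{t,x}\bar U|\leq C/t$ in $\cW$.
\end{lemma}

\begin{proof}
In the variable $y=N(x\mp t)$, the function $V=Nz_\pm$ solves $\partial_tV+2\mu V\partial_yV=0$. Its datum is bounded in $C^4$ uniformly in $N\geq1$. For $|\mu|$ small, independently of $N$, the method of characteristics gives a smooth solution on $[0,R^2]$ which is bounded in $C^4$. Hence $\|\partial_tV\|_{C^3}\leq C|\mu|$, and \eqref{eq:background} follows.

The base of a cone \eqref{eq:cone} with vertex in $\Sigma$ lies in $\frac{1-b}2\leq|y|\leq2R^2$. By \eqref{eq:scaling} and \eqref{eq:j0}, the two sides of \eqref{eq:rescaled} have the same datum on this set. They therefore agree on $\Sigma$.
\end{proof}

\subsection{One step of the evolution}
Let $\cX$ be the space of smooth maps $\phi:[-b,b]\to\R^4$ that satisfy \eqref{eq:support} with $t=1$. For an interval $I$ we write
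$$
\|\phi\|_{N,I}^2=\sum_{k=0}^2N^{-2k}\|\partial_x^k\phi\|_{L^2(I)}^2,\qquad \|\phi\|_N=\|\phi\|_{N,(-b,b)}.
$$
We extend $\zeta_+$ to the right and $\zeta_-$ to the left by Seeley's operator \cite{Seeley} and a cutoff, and we extend by zero in all other cases. This defines a linear map $E:\cX\to C_c^\infty((-1,1);\R^4)$ which is bounded in every $H^k$. Thus $\|E\phi\|_{N,\R}\leq C_E\|\phi\|_N$ for all $N\geq1$, with some $C_E\geq1$. We set
\begin{equation}\label{eq:C0}
C_0=C_E\Lambda^4.
\end{equation}

Given $\phi\in\cX$, let $U$ be the smooth solution of \eqref{eq:z}--\eqref{eq:w} on the whole line with $U(1)=\bar U_N(1)+E\phi$. If it exists up to $t=R^2$, we define
$$
\Phi_N(\phi)(x)=(U-\bar U_N)(R^2,R^2x),\qquad |x|\leq b.
$$
The next step is performed with the parameter $N'=N(R/\Lambda)^2$.

\begin{defi}
Let $N\to\infty$ along a sequence, and let $\varphi\in\cX$ be a corresponding sequence with $\|\varphi\|_N$ bounded and transversal components $w_\pm$. We say that $(\varphi,N)$ has \emph{envelope} $\alpha$ if
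$$
w_{s_j}e^{-i\theta_j^N(1,\cdot)}\rightharpoonup\alpha_j\quad\text{in }L^2(-b,b)\qquad\text{for every }j\in\Z.
$$
\end{defi}

An envelope always exists along a subsequence. By the Riemann--Lebesgue lemma, the functions $\alpha_je^{i\theta_j}$ are asymptotically orthogonal. This gives the Bessel inequality
\begin{equation}\label{eq:bessel}
\|\alpha\|\leq\liminf\|\varphi\|_N.
\end{equation}

The next lemma states that $\cT$ governs the envelope, and that only the envelope can cause growth beyond the factor $C_0$. It is proved in Sections \ref{sec:energy} and \ref{sec:limit}.

\begin{lemma}\label{lemma:step}
There are $\varepsilon_0>0$ and $C\geq1$ with the following properties.
\begin{enumerate}[(a)]
\item If $N^{-1}+|\mu|+N^2\|\phi\|_N\leq\varepsilon_0$, then $U$ exists on $[1,R^2]$, the difference $U-\bar U_N$ satisfies \eqref{eq:support}, and
$$
\sup_{1\leq t\leq R^2}\|(U-\bar U_N)(t)\|_{N,\R}\leq C\|\phi\|_N.
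$$
In particular, $\Phi_N(\phi)\in\cX$.
\item Consider a sequence $(N,\mu,\delta,\phi)$ with $\delta>0$, $N^{-1}+|\mu|+N^2\delta\to0$ and $\|\phi\|_N=O(\delta)$. If $(\phi/\delta,N)$ has envelope $\alpha$, then $(\Phi_N(\phi)/\delta,N')$ has envelope $\cT\alpha$, and
\begin{equation}\label{eq:LY}
\limsup\frac{\|\Phi_N(\phi)\|_{N'}}{\delta}\leq C_0\limsup\frac{\|\phi\|_N}{\delta}+C\|\alpha\|.
\end{equation}
\end{enumerate}
\end{lemma}

\subsection{An invariant cone}
Let $P_J$ be the projection of $\cH$ onto the components $|j|\leq J$. For $J$ and $\kappa>0$ to be chosen, define
$$
p_N(\phi)=\Big\|\Pi\Big(1_{|j|\leq J}\,w_{s_j}e^{-i\theta_j^N(1,\cdot)}\Big)_{j\in\Z}\Big\|,
\qquad
\mathcal C_N=\{\phi\in\cX:\ p_N(\phi)\geq\kappa\|\phi\|_N\}.
$$
Since $\Pi$ has finite rank, $p_N(\varphi)\to\|\Pi P_J\alpha\|$ whenever $(\varphi,N)$ has envelope $\alpha$. Let $\psi_N\in\cX$ be the function whose only nonzero component is $w_+=2\alpha_0^*\cos\theta_0^N(1,\cdot)$.

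\begin{prop}\label{prop:cone}
There are $\kappa,\varepsilon_1>0$ and integers $J,m\geq1$ such that the following holds.
\begin{enumerate}[(a)]
\item If $N^{-1}\leq\varepsilon_1$, then $\psi_N\in\mathcal C_N$.
\item If $N^{-1}+|\mu|+N^2\|\phi\|_N\leq\varepsilon_1$, then Lemma \ref{lemma:step}(a) applies to $m$ consecutive steps starting from $\phi$. Let $\hat\phi$ be their result, and let $\hat N=N(R/\Lambda)^{2m}$. If in addition $\phi\in\mathcal C_N$, then
\begin{equation}\label{eq:invariance}
\hat\phi\in\mathcal C_{\hat N},\qquad p_{\hat N}(\hat\phi)\geq\rho^mp_N(\phi).
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
For any fixed $m$, the first assertion in (b) follows from Lemma \ref{lemma:step}(a) if $\varepsilon_1$ is small.

Consider a sequence with $\delta=\|\phi\|_N>0$ and $N^{-1}+|\mu|+N^2\delta\to0$. Along a subsequence, $(\phi/\delta,N)$ has an envelope $\alpha$, with $\|\alpha\|\leq1$. We may also assume that, for $0\leq n\leq m$, the norm of the $n$-th iterate divided by $\delta$ converges to some $X_n$. Each norm is taken with the parameter of that iterate. Lemma \ref{lemma:step}(b) and \eqref{eq:bessel} give
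$$
X_0=1,\qquad X_{n+1}\leq C_0X_n+C\|\cT^n\alpha\|,\qquad \|\cT^m\alpha\|\leq X_m.
$$
Let $y=\|\Pi\cT^m\alpha\|$. By \eqref{eq:dichotomy}, $\|\cT^n\alpha\|\leq C\rho^n+C\rho_+^{n-m}y$. Since $\rho_+>\rho>2C_0$, summing the geometric series yields
\begin{equation}\label{eq:Xm}
X_m\leq C_1(\rho^m+y),\qquad y\geq C_1^{-1}\rho_+^m\|\Pi\alpha\|,
\end{equation}
with $C_1$ independent of $m$, $J$ and $\kappa$.

We now choose the parameters. The family $(\psi_N,N)$ has envelope $\alpha^*$, and $P_J\alpha^*=\alpha^*$ for every $J$. Take
$$
\kappa=\min\Big\{\frac1{4C_1},\ \frac{\|\Pi\alpha^*\|}{2\sup_{N\geq1}\|\psi_N\|_N}\Big\}.
$$
As $\Pi$ has finite rank, we can fix $J$ with $\|\Pi(1-P_J)\|\leq\kappa/2$. Then we fix $m$ such that
$$
C_1^{-1}\rho_+^m\,\kappa/2\geq2\|\Pi\|\rho^m.
$$
With these choices, (a) holds for small $\varepsilon_1$.

Suppose that \eqref{eq:invariance} fails for arbitrarily small $\varepsilon_1$. We then obtain a sequence as above, with $\phi\in\mathcal C_N$, along which it fails. Since $\|\Pi P_J\alpha\|\geq\kappa$, we have $\|\Pi\alpha\|\geq\kappa/2$. By \eqref{eq:Xm}, it follows that $y\geq2\|\Pi\|\rho^m\geq\rho^m$, and hence $\kappa X_m\leq y/2$. Therefore
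$$
\lim\frac{p_{\hat N}(\hat\phi)}{\delta}=\|\Pi P_J\cT^m\alpha\|\geq y-\frac\kappa2X_m\geq\frac34y.
$$
On the other hand,
$$
\lim\frac{\kappa\|\hat\phi\|_{\hat N}}{\delta}=\kappa X_m\leq\frac y2,\qquad
\lim\frac{\rho^mp_N(\phi)}{\delta}\leq\rho^m\|\Pi\|\leq\frac y2.
$$
As $y>0$, \eqref{eq:invariance} holds far enough along the sequence. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:nl}}
The assertion about $\bar U$ is part of Lemma \ref{lemma:background}. Assume that $N^{-1},|\mu|\leq\varepsilon_1/3$ and $0<\delta\leq\kappa\varepsilon_1/(6N^2)$. Set
$$
t_k=R^{-2mk},\qquad N_k=N(\Lambda/R)^{2mk}.
$$
Since $\rho\geq\Lambda^4$, any $\phi\in\mathcal C_{N_k}$ with $p_{N_k}(\phi)\leq2\delta\rho^{-mk}$ satisfies
\begin{equation}\label{eq:small}
N_k^2\|\phi\|_{N_k}\leq2\kappa^{-1}N^2\delta\,t_k^2\leq\varepsilon_1/3.
\end{equation}
Thus Proposition \ref{prop:cone} applies to it.

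Fix $n\geq1$. For $\tau\geq0$ let $\phi_n(\tau)=\tau\psi_{N_n}$, and let $\phi_{k-1}(\tau)$ be the result of $m$ steps starting from $\phi_k(\tau)$ with parameter $N_k$. Call $\tau$ \emph{admissible} if, for all $0\leq k\leq n$, the function $\phi_k(\tau)$ is defined and
$$
\phi_k(\tau)\in\mathcal C_{N_k},\qquad p_{N_k}(\phi_k(\tau))\leq\delta\rho^{-mk}.
$$
The admissible set contains $0$ and is bounded. It is closed, by downward induction on $k$, using \eqref{eq:small} and the continuous dependence of smooth solutions on their data. Let $\tau_n$ be its maximum.

We claim that $p_N(\phi_0(\tau_n))=\delta$. Otherwise \eqref{eq:invariance} gives
$$
p_{N_k}(\phi_k(\tau_n))\leq\rho^{-mk}p_N(\phi_0(\tau_n))<\delta\rho^{-mk}\qquad\text{for all }k.
$$
By continuity and the invariance of the cones, slightly larger values of $\tau$ would then be admissible.

We undo the rescalings and join the $mn$ steps corresponding to $\tau_n$. By \eqref{eq:rescaled}, we obtain a Lipschitz function $\phi^{(n)}$ on $\cW\cap\{t\geq t_n\}$ such that $\bar U+\phi^{(n)}$ solves the system. It satisfies \eqref{eq:support} and $p_N(\phi^{(n)}(1))=\delta$. For $t_k\leq t\leq t_{k-1}$, Lemma \ref{lemma:step}(a), the Sobolev inequality and \eqref{eq:small} give
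$$
|\phi^{(n)}|+t|\partial_x\phi^{(n)}|\leq CN_k^2\|\phi_k(\tau_n)\|_{N_k}\leq CN^2\delta\,t^2,
$$
with $C$ independent of $k$ and $n$. The equation and the bound $|\partial_x\bar U|\leq C/t$ give the same estimate for $t|\partial_t\phi^{(n)}|$.

By the Arzel\`a--Ascoli theorem, a subsequence converges locally uniformly in $\cW$ to a function $\phi^\delta$. The equation, \eqref{eq:support} and \eqref{eq:phibound} pass to the limit, and so does the identity $p_N(\phi^\delta(1))=\delta$. Since $p_N$ depends only on the transversal components, the last assertion follows. \qed

\subsection{Energy estimates}\label{sec:energy}
We begin the proof of Lemma \ref{lemma:step}. Assume that $\|\phi\|_N\leq K\delta$ for a fixed $K$. For part (a) we take $\delta=\|\phi\|_N$, the case $\phi=0$ being trivial. Set
$$
\varphi=\delta^{-1}(U-\bar U_N),\qquad \varphi^k=N^{-k}\partial_x^k\varphi,\qquad k=0,1,2.
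$$
We work on a time interval where $\|\varphi\|_{N,\R}\leq M$, with $M$ to be fixed below. The symbols $o(\cdot)$ and $O(\cdot)$ refer to the limit $N^{-1}+|\mu|+N^2\delta\to0$, and they are uniform in time.

The Sobolev inequality gives $|\varphi^0|+|\varphi^1|\leq CMN^{1/2}$. Using also the equation and \eqref{eq:background}, we have in $L^\infty$
\begin{equation}\label{eq:close}
U-\bar U_N=o(1/N),\qquad \nabla_{t,x}(U-\bar U_N)=o(1),\qquad U=O(1/N).
\end{equation}

Let $A=DF$. We apply $N^{-k}\partial_x^k$ to $\partial_t\varphi+\delta^{-1}\partial_x(F(U)-F(\bar U_N))=0$ and obtain
\begin{equation}\label{eq:derivatives}
\partial_t\varphi^k+A(U)\partial_x\varphi^k
=-\sum_{r=0}^k\binom{k+1}{r+1}N^{-r}\partial_x^{r+1}\big(A(\bar U_N)\big)\varphi^{k-r}+o_{L^2}(1).
\end{equation}
Indeed, the sum comes from the linear part $A(\bar U_N)\varphi$ of the flux. The Taylor remainder contributes $(A(U)-A(\bar U_N))\partial_x\varphi^k$, which has been placed on the left. Each of its other terms is bounded by $C\delta N(|\varphi^0|+|\varphi^1|)\sum_{r\leq2}|\varphi^r|$, and hence is $O(\delta N^{3/2})$ in $L^2$.

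We have $A(0)=\operatorname{diag}(-1,-c,c,1)$. Let $\Delta(U)$ be the diagonal matrix of eigenvalues of $A(U)$. Let $L(U)$ be the matrix of left eigenvectors with diagonal entries equal to one, so that $LA=\Delta L$ and $L(0)=I$. Then
$$
Y^k=L(U)\varphi^k=\varphi^k+O_{L^2}(1/N)
$$
satisfies
\begin{equation}\label{eq:Y}
\partial_tY^k+\partial_x(\Delta Y^k)
=L\big(\partial_t\varphi^k+A\partial_x\varphi^k\big)+\big(\partial_tL+\partial_x(\Delta L)\big)\varphi^k.
\end{equation}

Let $\mathcal M$ denote the class of linear combinations of the functions
$$
g_l\,e^{\pm i(\theta_l-\theta_{l-1})},\qquad |l|\leq j_0,
$$
with coefficients independent of $N,\mu,\delta,\phi$ and $M$. By \eqref{eq:pump}, the components of $\partial_t\mathcal Z$ and $N^{-r}\partial_x^{r+1}\mathcal Z$ belong to $\mathcal M$ up to $O(1/N)$. By \eqref{eq:background}, \eqref{eq:close} and the chain rule, the entries of
$$
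N^{-r}\partial_x^{r+1}\big(A(\bar U_N)\big),\qquad \partial_tL,\qquad \partial_x(\Delta L),\qquad \partial_x\Delta
$$
belong to $\mathcal M$ up to $o_{L^\infty}(1)$. Their leading terms involve only the $z$-derivatives of $A$, $L$ and $\Delta$ at $U=0$, $\mu=0$. For $w=0$ and $\mu=0$, equations \eqref{eq:z}--\eqref{eq:w} show that $A$ is block diagonal with a constant $z$-block. The same then holds for $L$ and $\Delta$. Consequently, the leading terms vanish outside the $w$-block.

Let $Y_\pm^k$ be the two transversal components of $Y^k$, and let $\lambda_\pm=\pm c+O(1/N)$ be the corresponding eigenvalues. We have shown that $\partial_x\lambda_\pm\in\mathcal M+o_{L^\infty}(1)$ and that
\begin{equation}\label{eq:Ypm}
\partial_tY_\pm^k+\partial_x(\lambda_\pm Y_\pm^k)=\sum_{r\leq k}\ \sum_{s=\pm}\omega^{k,r}_{\pm,s}\,Y^r_s+o_{L^2}(1),
\qquad \omega^{k,r}_{\pm,s}\in\mathcal M.
\end{equation}
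For the longitudinal components, the right-hand side of \eqref{eq:Y} is $o_{L^2}(1)$ and the $x$-derivative of the speed is $o_{L^\infty}(1)$. Hence the energy $\mathcal E=\sum_{k\leq2}\|Y^k\|_{L^2}^2$ satisfies
\begin{equation}\label{eq:energy}
\frac{\mathrm d\mathcal E}{\mathrm dt}=\sum_{k,r\leq2}\ \sum_{s,s'=\pm}\int\tilde\omega^{k,r}_{s,s'}\,Y_s^kY_{s'}^r\dif x+o(1),
\qquad \tilde\omega^{k,r}_{s,s'}\in\mathcal M.
\end{equation}

\begin{proof}[Proof of Lemma \ref{lemma:step}(a)]
By \eqref{eq:energy}, $\mathcal E'\leq C\mathcal E+o(1)$ with $C$ independent of $M$. Gronwall's inequality gives $\|\varphi\|_{N,\R}\leq C'K+o(1)$, with $C'\geq C_E$ independent of $M$. The choice $M=2C'K$ closes the bootstrap. By \eqref{eq:close}, $U$ stays small and bounded in $C^1$. The standard continuation criterion for symmetrizable hyperbolic systems then extends it smoothly up to $t=R^2$.

It remains to check \eqref{eq:support}. Regarding $U$ as given, the pair $(u_2,v_2)$ solves the linear homogeneous system
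$$
\partial_t\begin{bmatrix}u_2\\v_2\end{bmatrix}
+\partial_x\left(\begin{bmatrix}0&-1\\|u|^{-1}-1&\mu v_2\end{bmatrix}\begin{bmatrix}u_2\\v_2\end{bmatrix}\right)=0.
$$
This system is strictly hyperbolic, with speeds $\pm c+o(1)$. As $c<a$, we get $w=0$ for $|x|\geq at$. In that region both $U$ and $\bar U_N$ solve \eqref{eq:scalar}. The backward characteristics of $z_+$ issued from $\{x\leq-at\}$ stay in this set, and on it the two functions $z_+$ agree at $t=1$. Hence $\zeta_+=0$ there. The argument for $\zeta_-$ is symmetric.
\end{proof}

\subsection{The high frequency limit}\label{sec:limit}

\begin{proof}[Proof of Lemma \ref{lemma:step}(b)]
We first identify the envelope. Let $W_\pm=w_\pm/\delta$ be the transversal components of $\varphi$, which are supported in $\Sigma$. By \eqref{eq:background} and \eqref{eq:close},
$$
\frac1\nu-\frac1{|u|}=h+o_{L^\infty}(1/N),\qquad
h=\frac{\mathcal Z_++\mathcal Z_-}{2\nu^2}=-\frac{4c}{N}\sum_{|l|\leq j_0}s_l\Lambda^{-l}g_l\sin(\theta_l-\theta_{l-1}).
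$$
By \eqref{eq:j0}, the $g_l$ with $|l|>j_0$ vanish on $\Sigma$, so there we may sum over all $l$. Equation \eqref{eq:w} becomes
\begin{equation}\label{eq:W}
D_\pm W_\pm=\mp\frac1{2c}\partial_x\big(h(W_++W_-)+o_{L^2}(1/N)\big).
\end{equation}
It also shows, together with \eqref{eq:close} and the bound on $\varphi^1$, that $D_\pm W_\pm$ is bounded in $L^\infty_tL^2_x$. This has two consequences.

First, $D_{s_j}(W_{s_j}e^{-i\theta_j})$ is bounded in the same space. Along a subsequence, $W_{s_j}e^{-i\theta_j}$ therefore converges weakly in $L^2_x$, uniformly in $t$, to some $\alpha_j(t)$ for every $j$. We have $\alpha(1)=\alpha$, and $\alpha(t)$ is bounded in $\ell^2(L^2)$ as in \eqref{eq:bessel}.

Second, if $\theta$ is a linear phase with $|D_\pm\theta|\to\infty$, an integration by parts gives $e^{i\theta}W_\pm\rightharpoonup0$ in $L^2(\Omega)$.

Multiplying \eqref{eq:W} by $e^{-i\theta_j}$, we find, in the sense of distributions,
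$$
D_{s_j}(W_{s_j}e^{-i\theta_j})
=\sum_ls_js_l\Lambda^{j-l}g_l\big(e^{i(\theta_l-\theta_{l-1})}-e^{-i(\theta_l-\theta_{l-1})}\big)e^{-i\theta_j}(W_++W_-)+o(1).
$$
One of the phases $\theta_l,\theta_{l-1}$ travels in the direction opposite to $\theta_j$, so all the terms containing $W_{s_j}$ tend to zero. A term containing $W_{-s_j}$ survives only if the other of these two phases cancels $\theta_j$. This happens exactly for $l=j$ with the first exponential, and for $l=j+1$ with the second. The limit of the right-hand side is thus $g_j\alpha_{j-1}+\Lambda^{-1}g_{j+1}\alpha_{j+1}$, and $\alpha(t)$ solves \eqref{eq:envelope}. By uniqueness, the whole sequence converges. Evaluating at $t=R^2$ and using \eqref{eq:scaling}, we conclude that $(\Phi_N(\phi)/\delta,N')$ has envelope $\cT\alpha$.

To prove \eqref{eq:LY}, we integrate \eqref{eq:energy} over $[1,R^2]$. Since the $Y^k$ are real, it suffices to find the limit of
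$$
I=\iint_\Omega g_l\,e^{-i(\theta_l-\theta_{l-1})}\,Y_s^kY_{s'}^r.
$$
By finite speed of propagation, all the $Y^k$ are supported in a fixed bounded set.

\emph{Case $s=s'$.} By \eqref{eq:Ypm}, the product $P=Y_s^kY_s^r$ satisfies
$$
P=O_{L^1}(1),\qquad \partial_tP+\partial_x(\lambda_sP)=O_{L^1}(1).
$$
By \eqref{eq:resonance}, $\xi=D_s(\theta_l-\theta_{l-1})$ is a nonzero constant multiple of $N$. The function $\chi=i\xi^{-1}g_le^{-i(\theta_l-\theta_{l-1})}$ therefore satisfies
$$
\chi=O(1/N),\qquad (\partial_t+\lambda_s\partial_x)\chi=g_le^{-i(\theta_l-\theta_{l-1})}+O(1/N).
$$
An integration by parts gives $I=O(1/N)$.

\emph{Case $s\neq s'$.} After exchanging the two factors if necessary, we have $s=s_l$ and $s'=s_{l-1}$. Set $y_j^k=e^{-i\theta_j}Y^k_{s_j}$, so that $I=\iint g_l\,y_l^k\,\overline{y_{l-1}^r}$. Since $\lambda_\pm\mp c=O(1/N)$, equation \eqref{eq:Ypm} gives
$$
D_{s_j}y_j^k=O_{L^2}(1)+\partial_x\big(O_{L^2}(1/N)\big),
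$$
which is precompact in $H^{-1}_{\rm loc}(\Omega)$. Integrating by parts $k$ times in $x$, we see that $y_j^k\rightharpoonup(i\Lambda^j)^k\alpha_j$. Proposition \ref{prop:divcurl} then yields
$$
\lim|I|\leq C\iint_\Omega|\alpha_l||\alpha_{l-1}|\leq C\|\alpha\|^2.
$$

Combining the two cases, we obtain
$$
\limsup\mathcal E(R^2)\leq\limsup\mathcal E(1)+C\|\alpha\|^2.
$$
Finally, $\mathcal E(1)^{1/2}\leq C_E\|\phi\|_N/\delta+o(1)$, and a change of variables gives
$$
\delta^{-1}\|\Phi_N(\phi)\|_{N'}\leq\Lambda^4\|\varphi(R^2)\|_{N,\R}=\Lambda^4\mathcal E(R^2)^{1/2}+o(1).
$$
This proves \eqref{eq:LY} with the constant \eqref{eq:C0}.
\end{proof}

\appendix
\section{Proof of Theorem \ref{thm:main}(i)}\label{sec:app}

We work in the variables $(u,v)$. Subtracting the linear function $(\nu-1)u_1$ from $\eta$ does not affect \eqref{eq:entropy}, and turns its gradient into $V=(\sigma,v)$. The flux of \eqref{eq:system} is $\nabla\Psi(V)$, where
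$$
\Psi(V)=-\sigma\cdot v+\mu\Big(\frac{\sigma_1^3}{3}+\sigma_1v_1^2+\frac{v_2^3}{3}\Big).
$$
Hence the modified $\eta$ is an entropy with flux $V\cdot\nabla\Psi(V)-\Psi(V)$. The Hessian of $\frac12(|u|-1)^2$ has the eigenvalue $1$ in the direction of $u$, and the eigenvalue $1-1/|u|$ in the orthogonal direction. Thus $\eta$ is uniformly convex near $U_*$.

For $\mu=0$ the characteristic speeds are $\pm1$ and $\pm\sqrt{1-1/|u|}$, which are distinct. The first two are constant. The last two depend only on $|u|$, and the $u$-components of their eigenvectors are orthogonal to $u$. All four fields are therefore linearly degenerate.

For $(U,\mu)$ near $(U_*,0)$, the eigenvalues $\lambda_i$ remain simple, and they and the right eigenvectors $r_i$ are smooth. The function $\nabla\lambda_i\cdot r_i$ vanishes identically for $\mu=0$, so it equals $\mu\,n_i(U,\mu)$ with $n_i$ smooth. In the coordinates $(z_-,w_-,w_+,z_+)$, the matrix $DF$ at the rest state is diagonal. Normalizing $r_i$ to be the $i$-th coordinate vector there, we have $\nabla\lambda_i\cdot r_i=\partial_i^2F_i$ at that point. By \eqref{eq:z}--\eqref{eq:w}, this equals $2\mu$ for $z_\pm$ and $\mp c\mu$ for $w_\pm$. Hence $n_i\neq0$ near $(U_*,0)$. The four fields are thus genuinely nonlinear on a fixed ball $\mathcal B$ for all small $\mu\neq0$. \qed

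\begin{thebibliography}{99}

\bibitem{ABC} D.~Albritton, E.~Bru\'e, M.~Colombo, C.~De Lellis, V.~Giri, M.~Janisch, H.~Kwon, \emph{Instability and non-uniqueness for the 2D Euler equations, after M.~Vishik}, Ann. of Math. Stud. 219, 2024.

\bibitem{BB05} S.~Bianchini, A.~Bressan, Vanishing viscosity solutions of nonlinear hyperbolic systems, \emph{Ann. of Math.} 161 (2005).

\bibitem{Bressan24} A.~Bressan, One dimensional hyperbolic conservation laws: past and future, \emph{J. Hyperbolic Differ. Equ.} 21 (2024).

\bibitem{BDL} A.~Bressan, C.~De Lellis, A remark on the uniqueness of solutions to hyperbolic conservation laws, \emph{Arch. Ration.\ Mech. Anal.} 247 (2023).

\bibitem{BG24} A.~Bressan, G.~Guerra, Unique solutions to hyperbolic conservation laws with a strictly convex entropy, \emph{J. Differential Equations} 387 (2024).

\bibitem{BLY} A.~Bressan, T.-P.~Liu, T.~Yang, $L^1$ stability estimates for $n\times n$ conservation laws, \emph{Arch. Ration.\ Mech. Anal.} 149 (1999).

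\bibitem{BMV} A.~Bressan, E.~Marconi, G.~Vaidya, Uniqueness domains for $L^\infty$ solutions of $2\times2$ hyperbolic conservation laws, preprint, 2025.

\bibitem{BS98} A.~Bressan, W.~Shen, Uniqueness for discontinuous ODE and conservation laws, \emph{Nonlinear Anal.} 34 (1998).

\bibitem{CFMS} \'A.~Castro, D.~Faraco, F.~Mengual, M.~Solera, A proof of Vishik's nonuniqueness Theorem for the forced 2D Euler equation, arXiv:2404.15995.

\bibitem{CKV} G.~Chen, S.~G.~Krupa, A.~F.~Vasseur, Uniqueness and weak-BV stability for $2\times2$ conservation laws, \emph{Arch. Ration.\ Mech. Anal.} 246 (2022).

\bibitem{CVY} R.~M.~Chen, A.~F.~Vasseur, C.~Yu, Non-uniqueness for continuous solutions to 1D hyperbolic systems, preprint, 2024.

\bibitem{CDK} E.~Chiodaroli, C.~De Lellis, O.~Kreml, Global ill-posedness of the isentropic system of gas dynamics, \emph{Comm. Pure Appl. Math.} 68 (2015).

\bibitem{Choi} H.~Choi, Nonuniqueness of solutions to 2D incompressible Euler equations with unbounded vorticity, arXiv:2610.37653.

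\bibitem{Coiculescu} M.~P.~Coiculescu, Non-uniqueness of weak solutions to the unforced two-dimensional Euler equations with vorticity in $L^1\cap L^p$, Parts I and II, arXiv:2610.30655 and arXiv:2611.10211.

\bibitem{CJS} F.~Colombini, E.~Jannelli, S.~Spagnolo, Non-uniqueness in hyperbolic Cauchy problems, \emph{Ann. of Math.} 126 (1987).

\bibitem{Dafermos79} C.~M.~Dafermos, The second law of thermodynamics and stability, \emph{Arch. Ration.\ Mech. Anal.} 70 (1979).

\bibitem{DLS} C.~De Lellis, L.~Sz\'ekelyhidi, On admissibility criteria for weak solutions of the Euler equations, \emph{Arch. Ration.\ Mech. Anal.} 195 (2010).

\bibitem{DiPerna79} R.~J.~DiPerna, Uniqueness of solutions to hyperbolic conservation laws, \emph{Indiana Univ. Math. J.} 28 (1979).

\bibitem{Glimm} J.~Glimm, Solutions in the large for nonlinear hyperbolic systems of equations, \emph{Comm. Pure Appl. Math.} 18 (1965).

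\bibitem{GL} J.~Glimm, P.~D.~Lax, Decay of solutions of systems of nonlinear hyperbolic conservation laws, \emph{Mem. Amer. Math. Soc.} 101 (1970).

\bibitem{HQSZ} T.~Y.~Hou, X.~Qin, P.~Song, W.~Zhang, Nonuniqueness of the 2D Euler evolutions with $L^1\cap L^p$ vorticity, arXiv:2610.40553.

\bibitem{HQSZ2} T.~Y.~Hou, X.~Qin, P.~Song, W.~Zhang, A viscous cascade construction of nonunique Leray--Hopf solutions to the unforced 3D Navier--Stokes equations, arXiv:2611.06117.

\bibitem{JS15} H.~Jia, V.~\v{S}ver\'ak, Are the incompressible 3d Navier--Stokes equations locally ill-posed in the natural energy space?, \emph{J. Funct. Anal.} 268 (2015).

\bibitem{JMR93} J.-L.~Joly, G.~M\'etivier, J.~Rauch, Resonant one dimensional nonlinear geometric optics, \emph{J. Funct. Anal.} 114 (1993).

\bibitem{JMR94} J.-L.~Joly, G.~M\'etivier, J.~Rauch, A nonlinear instability for $3\times3$ systems of conservation laws, \emph{Comm. Math. Phys.} 162 (1994).

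\bibitem{Kato} T.~Kato, \emph{Perturbation theory for linear operators}, Springer, 1995.

\bibitem{KK80} B.~L.~Keyfitz, H.~C.~Kranzer, A system of non-strictly hyperbolic conservation laws arising in elasticity theory, \emph{Arch. Ration.\ Mech. Anal.} 72 (1980).

\bibitem{Krupa} S.~G.~Krupa, Are $L^\infty$ solutions to hyperbolic systems of conservation laws unique?, preprint, 2025.

\bibitem{Kruzhkov} S.~N.~Kruzhkov, First order quasilinear equations in several independent variables, \emph{Mat. Sb.} 81 (1970).

\bibitem{LeFloch} P.~G.~LeFloch, \emph{Hyperbolic systems of conservation laws: the theory of classical and nonclassical shock waves}, Birkh\"auser, 2002.

\bibitem{MR84} A.~Majda, R.~Rosales, Resonantly interacting weakly nonlinear hyperbolic waves I, \emph{Stud. Appl. Math.} 71 (1984).

\bibitem{Metivier} G.~M\'etivier, Counterexamples to Holmgren's uniqueness for analytic non linear Cauchy problems, \emph{Invent. Math.} 112 (1993).

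\bibitem{Murat} F.~Murat, Compacit\'e par compensation, \emph{Ann. Scuola Norm. Sup. Pisa} 5 (1978).

\bibitem{Rayleigh} Lord Rayleigh, On maintained vibrations, \emph{Philos. Mag.} 15 (1883).

\bibitem{Seeley} R.~T.~Seeley, Extension of $C^\infty$ functions defined in a half space, \emph{Proc. Amer. Math. Soc.} 15 (1964).

\bibitem{Sever} M.~Sever, Uniqueness failure for entropy solutions of hyperbolic systems of conservation laws, \emph{Comm. Pure Appl. Math.} 42 (1989).

\bibitem{Smith} R.~G.~Smith, The Riemann problem in gas dynamics, \emph{Trans. Amer. Math. Soc.} 249 (1979).

\bibitem{Tartar} L.~Tartar, Compensated compactness and applications to partial differential equations, in \emph{Nonlinear analysis and mechanics: Heriot--Watt Symposium IV}, Pitman, 1979.

\bibitem{Vishik} M.~Vishik, Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid, Parts I and II, arXiv:1805.09426 and arXiv:1805.09440.

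\end{thebibliography}
\end{document}
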